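\documentclass[aip,jcp,preprint]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tor}{\mathbb{T}}

\begin{document}

\title{Exact phase coexistence in hard-core double-Yukawa fluids with a finite screening length}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is proved, without any closure or perturbative approximation, that three-dimensional hard-core multi-Yukawa fluids undergo a first-order transition with a jump in density when the screening length of the attraction is large but finite. The result holds for almost every attraction strength at which the van der Waals theory predicts coexistence, and requires no assumption on the dense hard-sphere fluid. If $\gamma$ is the inverse screening length, the coexistence pressure and densities differ from those of the Maxwell construction by $O(\gamma^{1/2})$ and $O(\gamma^{1/4})$, respectively. For double-Yukawa fluids with two long tails, the attractive one being the longer, the boundary in parameter space of the region where this transition occurs is obtained in closed form. The screening length required by the proof is not estimated.
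\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A basic task of liquid-state theory is to decide from the pair potential whether a fluid condenses. The hard-core multi-Yukawa (HCMY) fluid, and especially its double-Yukawa (HCDY) version, is a standard model for this question. It has been studied with the mean spherical and related approximations,\cite{Waisman,Tang,Lin} with self-consistent integral equations\cite{Pini} and by simulation.\cite{Lin,Pini,AW} Montes, Robles and L\'opez de Haro\cite{MRL} obtained an analytical equation of state (EOS) for it from first-order perturbation theory. By sampling 2000 HCDY potentials, they identified regions of parameter space with and without a liquid-vapor transition. They cautioned that the approximations involved make this evidence inconclusive. A similar reservation applies to the more refined theories, since none of them shows that the exact isotherms have a flat portion.

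Exact results are scarce. Kac, Uhlenbeck and Hemmer\cite{KUH} and Lebowitz and Penrose\cite{LP} derived the Maxwell construction in the limit of an infinitely long-ranged attraction. This does not imply a transition before the limit is taken, and in one dimension there is none. Away from the limit, continuum transitions have been proved for symmetric mixtures,\cite{RuelleWR} for fluids with a long-range four-body repulsion,\cite{LMP,PT} and for saturated many-body interactions.\cite{DR} Two recent preprints\cite{OAI} construct special radial pair potentials whose free energy has a corner as a function of temperature. The work closest to ours is that of He, Jauslin, Lebowitz and Peled.\cite{HJLP} They proved coexistence at finite range after modifying the model to make it reflection positive: space is cut into fixed boxes, the attraction depends only on the boxes that contain the particles, and the hard core acts only inside a box. To our knowledge, the problem has remained open for hard spheres with an ordinary attractive tail.

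Here we solve it for the unmodified HCMY potential with a sufficiently long screening length. The difficulty is that the two phases are not related by a symmetry, and that the usual substitute for a symmetry, Pirogov--Sinai theory,\cite{PS,Presutti} needs a control of correlations that is not available for dense hard spheres. We avoid that requirement. If a periodic sample is nearly pure in one phase or the other, an entropy inequality of Shearer\cite{Shearer} bounds the free energy of either phase in a region of any shape, with only a small surface error. A Peierls argument\cite{Peierls} then shows that the sample is even purer than assumed. By continuity, purity persists as the sample grows.

Section \ref{Theor} states and proves the results for the HCMY fluid. In Sect.\ \ref{HCDY} we specialize them to the HCDY fluid and compare them with first-order perturbation theory. Section \ref{Conclu} summarizes what has been established and what remains open.

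\section{Theoretical framework}
\label{Theor}

\subsection{The HCMY fluid with long tails}
\label{model}

We take the hard-core diameter as the unit of length. The pair potential is infinite for $r<1$, and
\begin{equation}
\phi(r)=-\frac1r\sum_{i=1}^n\epsilon_i e^{-\lambda_i(r-1)},\qquad r\ge1 .
\end{equation}
Let $\beta=1/k_BT$ and let $\gamma>0$ be small. For $i\le n_0$ we set $\lambda_i=\gamma s_i$ and $4\pi\beta\epsilon_ie^{\lambda_i}=\gamma^2\alpha_i$, with $s_i>0$ and $\alpha_i$ fixed. These terms contribute $-\gamma^3J(\gamma r)$ to $\beta\phi$, where $J$, its Fourier transform and its integral are
\begin{equation}
J(x)=\sum_{i\le n_0}\frac{\alpha_ie^{-s_i|x|}}{4\pi|x|},\qquad
\hat J(k)=\sum_{i\le n_0}\frac{\alpha_i}{s_i^2+k^2},\qquad a=\hat J(0).
\end{equation}
For $i>n_0$ we keep $\lambda_i>0$ fixed and let $\beta\epsilon_i=K_i+O(\gamma)$, with $K_i$ fixed and arbitrary. The hard core and these short tails, with $\beta\epsilon_i=K_i$, define the reference fluid.

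Let $\mu$ be the logarithm of the activity. We denote by $\Pi(\mu)$ the exact value of $\beta P$ for the HCMY fluid, and by $p(\mu)$ the one for the reference fluid. These thermodynamic limits exist and are the same for free and periodic boundary conditions.\cite{Ruelle} Both functions are convex, and their slope is the density. The reference free energy density $f(\rho)=\sup_\mu[\mu\rho-p(\mu)]$ is convex and lower semicontinuous. It is finite between zero density and close packing, and infinite outside $[0,2]$.

Throughout, $C$ and $c$ are positive constants that may change from line to line. They may depend on the fixed parameters and on a bounded range of chemical potentials, but never on $\gamma$, on the size of the system or on the region considered.

We say that the long tails \emph{favor uniform condensation} if
\begin{equation}
a>0\qquad\text{and}\qquad a-\hat J(k)\ge\frac{c\,k^2}{1+k^2}\quad\text{for all }k .
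\label{A}
\end{equation}
This allows $J$ to change sign. A \emph{regular Maxwell construction} is a set of numbers $\mu_0$, $p_0$ and $\rho^-<\rho^+$ such that
\begin{equation}
W(\rho)\equiv f(\rho)-\tfrac12a\rho^2-\mu_0\rho+p_0\ \ge\ c\,\delta(\rho)^2,\qquad W(\rho^\pm)=0,
\label{reg}
\end{equation}
where $\delta(\rho)=\min_\pm|\rho-\rho^\pm|$. Finally, $a_c$ is the supremum of the values of $a$ for which $f-a\rho^2/2$ is convex. The rest of this section proves the following statements.

\medskip
\noindent\textbf{Theorem 1.} \emph{The number $a_c$ is finite, and a regular Maxwell construction exists for Lebesgue-almost every $a>a_c$. Whenever Eqs.\ (\ref{A}) and (\ref{reg}) hold, there is a $\gamma_0>0$ such that, for each $0<\gamma<\gamma_0$, the HCMY fluid has a first-order transition at some $\mu=\mu^*$, with}
\begin{equation}
|\mu^*-\mu_0|+|\Pi(\mu^*)-p_0|\le C\gamma^{1/2},\qquad
|\Pi'(\mu^*\pm0)-\rho^\pm|\le C\gamma^{1/4}.
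\label{main}
\end{equation}

\noindent\textbf{Theorem 2.} \emph{If $a<0$ and $\hat J\le0$, every jump of the density in a given bounded range of $\mu$ is at most $C\gamma^{1/4}$.}

\subsection{Regularity of the Maxwell construction}
\label{maxwell}

If $f-a\rho^2/2$ is convex, then $at^2\le f(0)+f(2t)-2f(t)$ for small $t>0$, so $a_c$ is finite. For hard spheres this bound can be made explicit. With $v=4\pi/3$, inserting the particles one at a time gives
\[
0\le f(\rho)-\rho\ln\rho+\rho\le-\int_0^\rho\ln(1-vx)\,dx,\qquad \rho\le1/v .
\]
The choice $2t=1/v$ then yields
\begin{equation}
a_c\le\frac{16\pi}{3}(1+\ln2)\qquad\text{(hard-sphere reference)}.
\label{ac}
\end{equation}

For a general reference fluid and $t$ strictly between zero and close packing, let
\[
G_t(a)=\min_m\int\left(f-\tfrac12a\rho^2\right)dm ,
\]
where $m$ runs over the probability measures on $[0,2]$ with mean $t$. This is the convex envelope of $f-a\rho^2/2$ at $t$. As a function of $a$ it is concave and Lipschitz, so it has a second-order Taylor expansion almost everywhere. Thus, for almost every $a$ and each rational $t$, there is a $C$ such that
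\begin{equation}
G_t(a+y)\ge G_t(a)+yG_t'(a)-Cy^2\qquad\text{for all }y .
\label{alex}
\end{equation}

Take such an $a>a_c$. Then $f-a\rho^2/2$ exceeds its envelope on an open interval, in which we pick a rational $t$. Let $\mu_0\rho-p_0$ be a supporting line of the envelope at $t$, so that $W\ge0$ and $W(t)>0$. A minimizing measure is carried by the zeros of $W$. Hence there are zeros $\rho^-<t<\rho^+$. The measure $m_0$ on these two points with mean $t$ is a minimizer, and therefore $G_t'(a)=-\frac12\int\rho^2dm_0$.

For any $m$ with mean $t$, put
\[
\Theta=\int\rho^2\,d(m-m_0)=\int(\rho-\rho^-)(\rho-\rho^+)\,dm .
\]
Using $m$ as a trial measure for $G_t(a+y)$ in Eq.\ (\ref{alex}) gives $\int W\,dm\ge y\Theta/2-Cy^2$ for all $y$, that is, $\int W\,dm\ge c\,\Theta^2$. For $\rho\ge t$ we choose $m$ on $\{\rho^-,\rho\}$. Then $\Theta=(t-\rho^-)(\rho-\rho^+)$, and so $W(\rho)\ge c(\rho-\rho^+)^2$. For $\rho\le t$ we choose $m$ on $\{\rho,\rho^+\}$ and get $W(\rho)\ge c(\rho-\rho^-)^2$. This proves Eq.\ (\ref{reg}) and the first assertion of Theorem 1.

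\subsection{Coarse graining and the equation of state}
\label{coarse}

We now use the scaled position $x=\gamma r$ and write
\[
M=\gamma^{-3},\qquad h=\gamma^{1/2}.
\]
The fluid is placed on a torus $\Tor$ of scaled side $L\ge8$, where $L$ is a real number, so its physical volume is $ML^3$. The tails are set to zero for $r<1$ and summed over periodic images, and $J$ is periodized as well. Let $\Xi$ be the grand partition function, $\nu$ the grand-canonical measure and $\Pi_L=\ln\Xi/ML^3$.

Divide $\Tor$ into $\ell^3$ equal cubic \emph{blocks}, with $\ell=\lfloor L\rfloor$. Two blocks are neighbors if they touch, and $|X-Y|$ is the number of steps in a shortest path of neighbors from $X$ to $Y$. A \emph{region} $A$ is a union of blocks, and $|A|$ is their number. Each block is further divided into $\lceil1/h\rceil^3$ equal cubic \emph{cells}, whose physical volume $v_0$ is of order $h^{-3}$. The coarse-grained density $\rho(x)$ equals $N_z/v_0$ in a cell $z$ holding $N_z$ particles. For small $\gamma$ the hard core ensures that $0\le\rho\le2$.

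We write $g_A=g1_A$ for the restriction of a function, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\Tor)$, and $Jg$ for the convolution. For some $b>0$,
\begin{equation}
\sup_{x\in X}\int_Y|J(x-y)|\,dy\le Ce^{-b|X-Y|},\qquad
|\langle g_X,Jg_Y\rangle|\le Ce^{-b|X-Y|}\|g_X\|\,\|g_Y\| ,
\label{kernel}
\end{equation}
where the second bound follows from the first by the Cauchy--Schwarz inequality.

Let $H_A$ be $\beta$ times the tail energy of the particles in $A$, minus $\mu$ times their number. Let $H_{XY}$ be $\beta$ times the tail energy between two different blocks, and $U_z$ be $\beta$ times the reference energy inside the cell $z$. If the hard core is respected within each block, then
\begin{align}
H_{XY}&=-M\langle\rho_X,J\rho_Y\rangle+O\!\left(Mh\,e^{-b|X-Y|}\right),\label{HXY}\\
H_X&=\sum_{z\subset X}(U_z-\mu N_z)-\tfrac12M\langle\rho_X,J\rho_X\rangle+O(Mh).\label{HX}
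\end{align}
To see this, recall that the hard core bounds the number of particles in any unit ball. Pairs in equal or touching cells contribute at most $C\gamma^2\int_0^{C/h}r\,dr\le Ch^2$ per particle to the long tails, and the same holds for the corresponding integrals. For any other pair of cells, replacing $J$ by its average changes it by at most $Ch$ times the local maximum of $|\nabla J|$, and $|\nabla J(x)|\le C|x|^{-2}e^{-2b|x|}$ is integrable. The short tails decay exponentially on the microscopic scale. Between different cells they give a surface term $O(h^{-2})=O(hv_0)$ per cell, and the $O(\gamma)$ change of their amplitudes costs $O(\gamma)$ per particle. The same counting shows that the tail energy of any one particle is bounded uniformly in $\gamma$ and $L$.

The reference partition function of a cell satisfies
\begin{equation}
\ln\Xi_z(\mu)=v_0\,[\,p(\mu)+O(h)\,].
\label{cell}
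\end{equation}
Indeed, fill a large cube with copies of the cell. Dropping the hard core between copies bounds its partition function from above, and separating the copies by empty gaps of unit width bounds it from below. In both cases the error is a surface term.

Let $\pi$ be a state, that is, a probability measure on hard-core configurations. Denote by $D_A(\pi)$ the relative entropy of its restriction to $A$ with respect to the ideal gas of unit activity, and define the grand potential
\[
\Omega_A(\pi)=D_A(\pi)-M\,\mathrm{vol}(A)+\E_\pi H_A .
\]
For any bounded observable $R$ in $A$, the Gibbs--Bogoliubov inequality reads $\Omega_A(\pi)+\E_\pi R\ge-\ln\mathrm{Tr}_A\,e^{-H_A-R}$. Here $\mathrm{Tr}_A$ is the grand-canonical sum over hard-core configurations in $A$. Moreover, for any event $E$ of positive probability,
\begin{equation}
\Omega_\Tor(\pi)\ge-\ln\Xi,\qquad \Omega_\Tor\big(\nu(\cdot|E)\big)=-\ln\Xi-\ln\nu(E).
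\label{GB}
\end{equation}

For every bounded function $m(\rho)$ we have
\begin{equation}
\Omega_A(\pi)\ge M\,\E_\pi\!\left[\int_A\big[(m(\rho)-\mu)\rho-p(m(\rho))\big]dx-\tfrac12\langle\rho_A,J\rho_A\rangle\right]-CMh|A| .
\label{local}
\end{equation}
To prove it, take $-R/M$ equal to the quantity inside the expectation, use Eqs.\ (\ref{HXY}) and (\ref{HX}), and drop the hard core between cells. The trace then factorizes. In one cell, the term with $N$ particles is at most $\Xi_z(m)e^{-v_0p(m)}$ with $m=m(N/v_0)$, which is at most $e^{Chv_0}$ by Eq.\ (\ref{cell}). There are at most $2v_0+1\le e^{Chv_0}$ such terms, and Eq.\ (\ref{local}) follows.

For a bound in the other direction, shrink each cell by one diameter and fill the cells independently with the reference fluid at chemical potential $\mu+at$, where $t\in[0,2]$. If $\bar t$ is the resulting mean density, then $\E\langle\rho,J\rho\rangle=L^3[a\bar t^{\,2}+O(h^2)]$. With this trial state, Eqs.\ (\ref{HXY})--(\ref{GB}) give
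\begin{equation}
\Pi_L(\mu)\ge p(\mu+at)-\tfrac12at^2+\tfrac12a(\bar t-t)^2-Ch .
\label{trial}
\end{equation}

It follows that, uniformly in $L$,
\begin{equation}
\Pi_L(\mu)=\Pi_0(\mu)+O(h),\qquad \Pi_0(\mu)=\operatorname*{ext}_{t}\left[p(\mu+at)-\tfrac12at^2\right].
\label{EOS}
\end{equation}
The extremum is a maximum under Eq.\ (\ref{A}) and a minimum under the hypotheses of Theorem 2, and it is attained in $[0,2]$. In the first case, use Eq.\ (\ref{local}) with $A=\Tor$, $\pi=\nu$ and $m(\rho)=\mu+a\rho$, together with $\langle\rho,J\rho\rangle\le a\|\rho\|^2$, and optimize Eq.\ (\ref{trial}). In the second case, use the constant $m=\mu+at$ together with $\langle\rho-t,J(\rho-t)\rangle\le0$, and take in Eq.\ (\ref{trial}) a fixed point of the continuous map $t\mapsto\bar t$. Equation (\ref{EOS}) is a quantitative form of the Lebowitz--Penrose theorem.\cite{LP} An estimate of the same form and rate, for compactly supported attractions, is used in Ref.\ \onlinecite{OAI}.

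Theorem 2 is now immediate. For $a<0$ we have $\Pi_0(\mu)=\min_m[p(m)+(m-\mu)^2/2|a|]$, whose second differences with step $y$ are at most $y^2/|a|$. By convexity, a jump of $\Pi'$ at $\mu$ is at most
\[
\frac{\Pi(\mu+y)+\Pi(\mu-y)-2\Pi(\mu)}{y}\le\frac{y}{|a|}+\frac{Ch}{y},
\]
and we take $y=\sqrt h$. Theorem 1 requires much more, because an error $O(h)$ could round off the corner of $\Pi_0$.

\subsection{The coexistence point of a finite sample}
\label{finite}

From now on we assume Eqs.\ (\ref{A}) and (\ref{reg}). Since $p$ is the Legendre transform of $f$, we have $\Pi_0(\mu)=p_0+\max_\rho[(\mu-\mu_0)\rho-W(\rho)]$. Hence
\begin{equation}
0\le\Pi_0(\mu)-p_0-\max_\pm\,(\mu-\mu_0)\rho^\pm\le C(\mu-\mu_0)^2 .
\label{corner}
\end{equation}
By Eqs.\ (\ref{EOS}) and (\ref{corner}), the strictly convex function $\Pi_L(\mu)-\mu(\rho^++\rho^-)/2$ has a unique minimizer $\mu_L$, and
\begin{equation}
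|\mu_L-\mu_0|+|\Pi_L(\mu_L)-p_0|\le Ch .
\label{muL}
\end{equation}
We fix $\mu=\mu_L$. The overall density $\bar\rho=N/ML^3$ then has mean $(\rho^++\rho^-)/2$. Our aim is to prove that
\begin{equation}
q(L)=\E_\nu\,\delta(\bar\rho)
\end{equation}
is small for all $L$, so that $\bar\rho$ is nevertheless almost always close to $\rho^+$ or to $\rho^-$.

Define
\begin{align}
V(\rho)&=\tfrac12a\rho^2-p(\mu_0+a\rho)+p_0=\min_t\left[W(t)+\tfrac12a(\rho-t)^2\right],\\
F(g)&=\int_\Tor V(g)\,dx+\tfrac12\langle g,(a-J)g\rangle .
\end{align}
By Eq.\ (\ref{reg}), $V(\rho^\pm)=0$ and $V\ge c\,\delta^2$. Equation (\ref{local}) with $m(\rho)=\mu_0+a\rho$, combined with Eq.\ (\ref{muL}), becomes
\begin{equation}
\Omega_A(\pi)\ge-\frac{|A|}{\ell^3}\ln\Xi+M\,\E_\pi\!\left[\int_A\left(V(\rho)+\tfrac12a\rho^2\right)dx-\tfrac12\langle\rho_A,J\rho_A\rangle\right]-CMh|A| .
\label{local2}
\end{equation}

For a profile $g$ and a block $X$, let $e_X(g)=\min_\pm\|(g-\rho^\pm)_X\|^2$. The minimizing sign, taken as $+$ in case of a tie, is the \emph{label} of $X$. For any labeling $\tau$ of the blocks, $\rho^\tau$ is the profile equal to $\rho^{\tau_X}$ on $X$. The \emph{interface} $S(\tau)$ is the set of blocks that have a neighbor with the opposite label. If $g$ has labels $\tau$, then
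\begin{equation}
F(g)\ge c\Big[\,|S(\tau)|+\sum_Xe_X(g)\Big].
\label{coercive}
\end{equation}
To check this, put $I_{XY}=\int_X\!\int_Y[g(x)-g(y)]^2dx\,dy$. Points of neighboring blocks are less than $7$ apart, and $\int_{|x|<7}(1-\cos k\cdot x)\,dx\le Ck^2/(1+k^2)$. Equation (\ref{A}) and Parseval's identity therefore give $\sum_{|X-Y|\le1}I_{XY}\le C\langle g,(a-J)g\rangle$. Comparing $g(x)$ with the value $\rho^\pm$ nearest to $g(y)$, and averaging over $y\in X$, gives $e_X\le CI_{XX}+C\int_X\delta(g)^2dx$. For neighbors with opposite labels, the triangle inequality gives $(\rho^+-\rho^-)^2\le C(e_X+e_Y+I_{XY})$. Summing these bounds proves Eq.\ (\ref{coercive}).

Let $\omega$ be the random labeling of the actual density $\rho$. Equation (\ref{local2}) with $A=\Tor$ and $\pi=\nu$ gives $\E_\nu F(\rho)\le ChL^3$. By Eq.\ (\ref{coercive}) and the Cauchy--Schwarz inequality,
\begin{equation}
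\E_\nu|S(\omega)|\le ChL^3,\qquad \E_\nu\int_\Tor|\rho-\rho^\omega|\,dx\le C\sqrt h\,L^3 .
\label{apriori}
\end{equation}

\subsection{The probability of an interface}
\label{peierls}

The central estimate is the following.

\medskip
\noindent\textbf{Lemma.} \emph{There are an integer $w\ge1$ and a number $q_0>0$, independent of $\gamma$ and $L$, such that the following holds for all small $\gamma$ and every $L$ with $q(L)\le q_0$. Let $\tau$ be a nonconstant labeling, let $B=S(\tau)$, and let $E$ be the event that $\omega=\tau$ on all blocks within distance $w$ of $B$. Then}
\begin{equation}
\nu(E)\le e^{-cM|B|}.
\label{P}
\end{equation}

We prove it in four steps, assuming $\nu(E)>0$. Put $\pi=\nu(\cdot|E)$ and $\xi=q_0+\sqrt h$. The constants in the four steps do not depend on $w$ or $q_0$, which are chosen at the end.

\medskip
\noindent\emph{Step 1: two nearly pure states.} Let $\nu^+$ and $\nu^-$ be the measure $\nu$ conditioned on $\bar\rho\ge(\rho^++\rho^-)/2$ and on the complementary event. Because $\bar\rho$ has mean $(\rho^++\rho^-)/2$, the probabilities of these events differ from $1/2$ by at most $q(L)/(\rho^+-\rho^-)$. We require $q_0\le(\rho^+-\rho^-)/4$, so that both are at least $1/4$. By Eq.\ (\ref{GB}), for $\sigma=\pm$,
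\begin{equation}
\Omega_\Tor(\nu^\sigma)\le-\ln\Xi+\ln4 .
\label{pure1}
\end{equation}
The function $\rho^\omega-\rho^\sigma$ does not change sign, so $\int|\rho-\rho^\sigma|\le2\int|\rho-\rho^\omega|+L^3|\bar\rho-\rho^\sigma|$. Since $\nu^\sigma$ is translation invariant, Eq.\ (\ref{apriori}) gives, for every block $X$,
\begin{equation}
\E_{\nu^\sigma}\int_X|\rho-\rho^\sigma|\,dx\le C\xi .
\label{pure2}
\end{equation}

\medskip
\noindent\emph{Step 2: the grand potential on each side of the interface.} Let $\Gamma_j$ be the set of blocks within distance $j$ of $B$. For an integer $k\le w$ to be chosen later, put $\Gamma=\Gamma_k$, and let $\Lambda_\sigma$ be the set of blocks outside $\Gamma$ where $\tau=\sigma$. Every path from $\Lambda_\sigma$ to its complement contains a block $Z$ of $\Gamma$. Applying this to shortest paths, we get
\begin{equation}
\sum_{X\in\Lambda_\sigma,\,Y\notin\Lambda_\sigma}e^{-b|X-Y|}\le\sum_{Z\in\Gamma}\Big(\sum_Xe^{-b|X-Z|}\Big)^2\le C|\Gamma| .
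\label{surface}
\end{equation}

Write $\Lambda=\Lambda_\sigma$ and $A=\Tor\setminus\Lambda$. Shearer's inequality\cite{Shearer} takes here the form
\begin{equation}
D_A(\nu^\sigma)\le\frac{|A|}{\ell^3}\,D_\Tor(\nu^\sigma).
\label{shearer}
\end{equation}
For completeness we recall its proof. Order the blocks, and let $d_X$ be the relative entropy of block $X$ conditional on all earlier ones, so that $D_\Tor=\sum_Xd_X$. The ideal gas is a product measure, so by convexity conditioning on fewer blocks can only lower $d_X$. Thus $D_{A'}\le\sum_{X\in A'}d_X$ for every region $A'$. Summing over the $\ell^3$ translates $A'$ of $A$ and using translation invariance gives Eq.\ (\ref{shearer}).

Translation invariance also gives the identity
\[
\E_{\nu^\sigma}H_A=\frac{|A|}{\ell^3}\,\E_{\nu^\sigma}H_\Tor-\frac12\sum_{X\in\Lambda,\,Y\in A}\E_{\nu^\sigma}H_{XY}.
\]
We evaluate the last sum with Eqs.\ (\ref{kernel}), (\ref{HXY}), (\ref{pure2}) and (\ref{surface}). Together with Eqs.\ (\ref{pure1}) and (\ref{shearer}), this yields
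\begin{equation}
\Omega_A(\nu^\sigma)\le-\frac{|A|}{\ell^3}\ln\Xi+\tfrac12M(\rho^\sigma)^2\langle1_\Lambda,J1_A\rangle+CM\xi|\Gamma|+\ln4 .
\label{outside}
\end{equation}

Next we build a trial state on $\Tor$. Sample the particles in $\Lambda$ from $\pi$ and, independently, those in $A$ from $\nu^\sigma$. Then delete the particles of $A$ lying within one diameter of $\Lambda$, which restores the hard-core condition. The emptied corridor has physical volume at most $C\gamma^{-2}|\Gamma|\le CMh|\Gamma|$. Discarding its contents cannot raise the relative entropy, and prescribing it to be empty adds exactly its volume. The energy changes by at most $C$ per deleted particle. Equations (\ref{HXY}), (\ref{GB}), (\ref{pure2}) and (\ref{surface}) therefore give
\[
-\ln\Xi\le\Omega_\Lambda(\pi)+\Omega_A(\nu^\sigma)-M\rho^\sigma\,\E_\pi\langle\rho_\Lambda,J1_A\rangle+CM\xi|\Gamma| .
\]
Substituting Eq.\ (\ref{outside}), we obtain
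\begin{equation}
\Omega_{\Lambda_\sigma}(\pi)\ge-\frac{|\Lambda_\sigma|}{\ell^3}\ln\Xi+M\rho^\sigma\,\E_\pi\big\langle(\rho-\tfrac12\rho^\sigma)_{\Lambda_\sigma},J1_{\Lambda_\sigma^c}\big\rangle-CM\xi|\Gamma|-\ln4 .
\label{inside}
\end{equation}
The volume term here is exact and is the same for both signs. No error is proportional to $|\Lambda_\sigma|$.

\medskip
\noindent\emph{Step 3: cancellation of the volume terms.} Relative entropy with respect to a product measure is superadditive. Hence, by Eqs.\ (\ref{HXY}) and (\ref{surface}),
\[
\Omega_\Tor(\pi)\ge\Omega_\Gamma(\pi)+\sum_\sigma\Omega_{\Lambda_\sigma}(\pi)-M\,\E_\pi\!\left[\langle\rho_\Gamma,J\rho_{\Gamma^c}\rangle+\langle\rho_{\Lambda_+},J\rho_{\Lambda_-}\rangle\right]-CMh|\Gamma| .
\]
The left side equals $-\ln\Xi-\ln\nu(E)$. On the right we insert Eq.\ (\ref{local2}) for $\Gamma$ and Eq.\ (\ref{inside}) for $\Lambda_\pm$. The terms in $\ln\Xi$ cancel, leaving
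\begin{equation}
-\ln\nu(E)\ge M\,\E_\pi\mathcal E-CM\xi|\Gamma|-2\ln4 ,
\label{cost}
\end{equation}
where
\begin{equation*}
\begin{split}
\mathcal E={}&\int_\Gamma\left(V(\rho)+\tfrac12a\rho^2\right)dx-\tfrac12\langle\rho_\Gamma,J\rho_\Gamma\rangle-\langle\rho_\Gamma,J\rho_{\Gamma^c}\rangle-\langle\rho_{\Lambda_+},J\rho_{\Lambda_-}\rangle\\
&+\sum_\sigma\rho^\sigma\big\langle(\rho-\tfrac12\rho^\sigma)_{\Lambda_\sigma},J1_{\Lambda_\sigma^c}\big\rangle .
\end{split}
\end{equation*}
Put $u=\rho-\rho^\tau$. Expanding in powers of $u_{\Lambda_\pm}$ and using $J1=a$, one finds
\begin{equation}
\mathcal E=F(\rho^\tau+u_\Gamma)-\langle u_\Gamma,Ju_{\Gamma^c}\rangle-\sum_\sigma\langle u_{\Lambda_\sigma},J(\rho^\tau-\rho^\sigma)\rangle-\langle u_{\Lambda_+},Ju_{\Lambda_-}\rangle .
\label{energy}
\end{equation}

\medskip
\noindent\emph{Step 4: choice of the cut.} Define
\[
Q_j=|B|+\E_\pi\|u_{\Gamma_j}\|^2,\qquad\text{so that}\qquad |B|\le Q_j\le C(j+1)^3|B| .
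\]
Given $0<\theta\le b/4$ and an integer $k_0\ge1$, let $k$ maximize $e^{-\theta j}Q_j$ over $j\ge k_0$. Then $e^{\theta(k-k_0)}\le C(k+1)^3$, so $k$ is bounded by an integer that depends only on $\theta$ and $k_0$. We take this integer as $w$. Maximality also gives
\begin{equation}
Q_{k+i}-Q_k\le(e^{\theta i}-1)\,Q_k,\qquad i\ge1 .
\label{growth}
\end{equation}

We now estimate the terms of Eq.\ (\ref{energy}). On the event $E$ the profile $\rho^\tau+u_\Gamma$ has labels $\tau$ everywhere, because $k\le w$. By Eq.\ (\ref{coercive}), the first term has mean at least $cQ_k$.

For the second term we use Eq.\ (\ref{kernel}) and $2\|u_X\|\,\|u_Y\|\le\theta^{1/2}\|u_X\|^2+\theta^{-1/2}\|u_Y\|^2$, with $X\in\Gamma$ and $Y\notin\Gamma$. A block of $\Gamma_{k+i}\setminus\Gamma_{k+i-1}$ is at distance at least $i$ from $\Gamma$. Hence, by Eq.\ (\ref{growth}),
\[
\E_\pi|\langle u_\Gamma,Ju_{\Gamma^c}\rangle|\le C\theta^{1/2}Q_k+C\theta^{-1/2}Q_k\sum_{i\ge1}e^{-bi/2}(e^{\theta i}-1)\le C\theta^{1/2}Q_k .
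\]

The last two terms involve only pairs of blocks with $X\notin\Gamma$ and $\tau_X\ne\tau_Y$. A shortest path from $X$ to $Y$ contains a block $Z\in B$, and $|X-Z|>k$. As in Eq.\ (\ref{surface}), these terms are at most $Ce^{-bk/2}|B|$ in absolute value.

Altogether, $\E_\pi\mathcal E\ge(c-C\theta^{1/2}-Ce^{-bk_0/2})Q_k$. We fix $\theta$ small and $k_0$ large so that this is at least $c|B|/2$, which also fixes $w$. Equation (\ref{cost}) becomes
\[
-\ln\nu(E)\ge M|B|\left[\tfrac12c-C(q_0+\sqrt h)(2w+1)^3\right]-2\ln4 .
\]
Choosing first $q_0$ and then $\gamma$ small enough proves the Lemma.

\subsection{The thermodynamic limit}
\label{limit}

We first show that, for small $\gamma$,
\begin{equation}
q(L)\le q_0\quad\Longrightarrow\quad q(L)\le C\sqrt h .
\label{boot}
\end{equation}

Split $S(\omega)$ into \emph{clusters} by linking blocks at distance at most $w$. The $w$-neighborhood of a cluster is connected and meets no other cluster. Call a pair of neighbors with opposite labels a broken bond. Both of its blocks lie in one cluster, to which the bond is assigned. A cluster $B$ is \emph{small} if it fits in a cube with at most $\ell/2$ blocks per side. In that case we let $\square_B$ be a smallest such cube, whose side is at most $w|B|$. Otherwise $B$ is \emph{large}, and $|B|>\ell/2w$.

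For a small cluster $B$ there is a labeling $\tau^B$ that equals $+$ outside $\square_B$ and whose broken bonds are exactly those of $B$. Indeed, copy $\square_B$ and its surrounding layer into $\mathbb Z^3$. Every triangle of mutual neighbors contains an even number of bonds of $B$. Every closed path in $\mathbb Z^3$ is a sum of such triangles modulo two, so it has the same property. We may therefore define $\tau^B_X$ by the parity of the number of bonds of $B$ on a path from $X$ to the exterior of the cube, which is connected. The product $\omega\tau^B$ has no broken bond in the $w$-neighborhood of $B$. Thus $\omega$ agrees there with $\tau^B$ or with $-\tau^B$, and the Lemma applies.

Now let $\tau^\infty=\omega\prod_{B\text{ small}}\tau^B$. Its interface is the union of the large clusters. If $B'$ is large and $B$ is small, then $\tau^B$ is constant on the $w$-neighborhood of $B'$. The constant is $+$, because $B'$ does not fit in $\square_B$. Thus $\omega=\tau^\infty$ within distance $w$ of $S(\tau^\infty)$, and the Lemma applies again.

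It remains to count. A nonconstant labeling is determined by its interface and by its values on it, so an interface of $j$ blocks belongs to at most $2^j$ labelings. At most $C^j$ linked sets of $j$ blocks contain a given block. A large cluster of $j$ blocks can be chosen in at most $\ell^3C^j\le(2wj)^3C^j$ ways. Since $j$ has fewer than $2^j$ ordered partitions, a union of large clusters with $j$ blocks in total can also be chosen in at most $C^j$ ways. By Eq.\ (\ref{P}), the probability that a large cluster exists, and the expected fraction of $\Tor$ covered by the cubes $\square_B$, are both at most
\[
\sum_{j\ge1}(wj)^3C^je^{-cMj}\le Ce^{-cM}.
\]
When there is no large cluster, $\tau^\infty$ is constant and $\omega$ equals this constant outside the cubes. Then $\delta(\bar\rho)$ is at most $L^{-3}\int|\rho-\rho^\omega|$ plus twice the covered fraction. With Eq.\ (\ref{apriori}) we obtain $q(L)\le C\sqrt h+Ce^{-cM}$, which proves Eq.\ (\ref{boot}).

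For $L=8$, Eq.\ (\ref{apriori}) shows that $\omega$ is constant except with probability $Ch$. Hence $q(8)\le C\sqrt h$ without any assumption. Fix $\gamma$ so small that $C\sqrt h\le q_0/2$ both here and in Eq.\ (\ref{boot}).

At fixed $\gamma$, the function $q(L)$ is continuous. In a bounded range of $L$ only finitely many particle numbers occur. Each configuration integral is continuous in $L$, as one sees by rescaling to the unit torus and using dominated convergence. The unique minimizer $\mu_L$ is then continuous as well, and the definition of $q$ makes no reference to blocks or cells. By Eq.\ (\ref{boot}), $q$ takes no value in $(q_0/2,q_0]$. Since it starts at or below $q_0/2$, we conclude that
\begin{equation}
q(L)\le C\sqrt h\qquad\text{for all }L\ge8 .
\end{equation}

By Step 1 and Markov's inequality, each of the two events $|\bar\rho-\rho^\pm|\le C\sqrt h$ has probability at least $1/8$. Thus, for both signs and all real $y$,
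\[
\Pi_L(\mu_L+y)-\Pi_L(\mu_L)=\frac{\ln\E_\nu e^{yN}}{ML^3}\ge y\rho^\pm-C\sqrt h\,|y|-\frac{\ln8}{ML^3}.
\]
Keeping $\gamma$ fixed, let $L\to\infty$ along a sequence on which $\mu_L$ converges to some $\mu^*$. The functions $\Pi_L$ are uniformly Lipschitz, so the inequality passes to the limit and gives
\[
\Pi'(\mu^*+0)\ge\rho^+-C\sqrt h,\qquad \Pi'(\mu^*-0)\le\rho^-+C\sqrt h .
\]
For small $\gamma$ the density therefore jumps at $\mu^*$. The opposite bounds on the two derivatives follow from convexity, by estimating difference quotients of step $\sqrt h$ with Eqs.\ (\ref{EOS}) and (\ref{corner}). Equation (\ref{muL}) gives the remaining part of Eq.\ (\ref{main}). This completes the proof of Theorem 1.

\section{Phase behavior of the hard-core double-Yukawa fluid}
\label{HCDY}

\subsection{Coexistence and the equation of state}

We now take $n=2$ and $\epsilon_1>0$, and use the variables $T^*=1/\beta\epsilon_1$ and $\kappa=\epsilon_2/\epsilon_1$ of Ref.\ \onlinecite{MRL}. We set $\gamma=\lambda_1$, so that $\alpha_1=4\pi e^{\lambda_1}/\lambda_1^2T^*$. Keeping $\alpha_1$ fixed means that $T^*$ is of order $\lambda_1^{-2}$. Three families of potentials fall within Sect.\ \ref{model}:

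\medskip
\noindent case A: $\lambda_2$ and $\kappa$ fixed, with a hard-sphere reference and $a=\alpha_1$;\\
case B: $\lambda_2$ and $\kappa/T^*$ fixed, with a hard-core Yukawa reference and $a=\alpha_1$;\\
case C: $s=\lambda_2/\lambda_1$ and $\tilde\kappa=\kappa e^{\lambda_2-\lambda_1}$ fixed, with a hard-sphere reference and $a=\alpha_1(1+\tilde\kappa/s^2)$.
\medskip

In cases A and B we have $a-\hat J(k)=ak^2/(1+k^2)$, so Eq.\ (\ref{A}) always holds. Whatever the sign and strength of the short tail, for almost every $a>a_c$ the exact isotherm has a flat portion for all sufficiently small $\lambda_1>0$. The choice $\kappa=0$ gives the same conclusion for the ordinary hard-core Yukawa fluid.

The first-order free energy per particle of Ref.\ \onlinecite{MRL} exceeds the hard-sphere one by $-2\pi\rho\sum_i\beta\epsilon_ie^{\lambda_i}G(\lambda_i)$, in units of $k_BT$. Here $G(t)$ is the Laplace transform of $rg_{HS}(r)$, with $g_{HS}$ the hard-sphere radial distribution function, and $G(t)=t^{-2}+O(1)$ for small $t$. In cases A and C, the compressibility factor of that theory therefore tends to
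\begin{equation}
Z=Z_{HS}(\rho)-\tfrac12a\rho .
\label{vdw}
\end{equation}
Under the hypotheses of Theorem 1, the Maxwell construction on Eq.\ (\ref{vdw}), with the exact $Z_{HS}$, describes a true transition of the fluid. It gives the coexistence pressure within $O(\lambda_1^{1/2})$ and the coexisting densities within $O(\lambda_1^{1/4})$.

\subsection{The condensation region in parameter space}

In case C the two tails compete on the same length scale, and
\begin{equation}
a-\hat J(k)=\frac{\alpha_1k^2}{1+k^2}\left[1+\frac{\tilde\kappa\,(1+k^2)}{s^2(s^2+k^2)}\right],\qquad
\hat J(k)=\alpha_1\frac{(s^2+\tilde\kappa)+(1+\tilde\kappa)k^2}{(1+k^2)(s^2+k^2)} .
\end{equation}
The bracket varies monotonically from $1+\tilde\kappa/s^4$ to $1+\tilde\kappa/s^2$. Hence Eq.\ (\ref{A}) holds exactly when $\tilde\kappa>-\min(s^2,s^4)$, while Theorem 2 applies when $\tilde\kappa<-\max(1,s^2)$.

For $\lambda_2\ge\lambda_1$ these two regions share the boundary
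\begin{equation}
\kappa=-\left(\frac{\lambda_2}{\lambda_1}\right)^2e^{\lambda_1-\lambda_2}.
\label{boundary}
\end{equation}
Above this surface the fluid has a first-order transition for almost every $a>a_c$ and all sufficiently small $\lambda_1$, with a density jump that stays bounded away from zero. Below it, at any fixed $\alpha_1$ and in any bounded range of $\mu$, all density jumps vanish as $\lambda_1\to0$. Equation (\ref{boundary}) is thus the exact long-range counterpart of the boundary sampled in Ref.\ \onlinecite{MRL}.

That work also found potentials with a well but no physical critical point, and left open whether this was an artifact of the first-order theory. For $\lambda_2>\lambda_1$, every potential below the surface (\ref{boundary}) has a well. Theorem 2 shows that, for long tails and temperatures of order $\lambda_1^{-2}$, the loss of the van der Waals transition is real. It makes no statement about much lower temperatures.

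For $\lambda_2<\lambda_1$, the interval $-1\le\tilde\kappa\le-s^4$ is left undecided. In its interior $\hat J$ has its maximum at a nonzero wave number, and modulated phases are expected.\cite{GP,AW}

Finally, let $T_c^*$ be the supremum of the temperatures at which the exact fluid has a density jump. Theorem 1 and Eq.\ (\ref{ac}) give, in case C with $\tilde\kappa>-\min(s^2,s^4)$,
\begin{equation}
\liminf_{\lambda_1\to0}\lambda_1^2\,T_c^*\ge\frac{3}{4(1+\ln2)}\left(1+\frac{\tilde\kappa}{s^2}\right)>0.44\left(1+\frac{\tilde\kappa}{s^2}\right).
\end{equation}
The same bound holds in case A with the last factor replaced by one. No approximate hard-sphere EOS enters it.

\section{Summary and concluding remarks}
\label{Conclu}

We have proved that HCMY fluids whose long tails favor uniform condensation have a first-order transition at a finite screening length, and we have bounded its distance from the Maxwell construction. The potential is radial, pairwise additive and exponentially decaying, and it has not been modified in any way. For HCDY fluids with two long tails and $\lambda_2\ge\lambda_1$, the region where this transition occurs is bounded by Eq.\ (\ref{boundary}).

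Coarse graining and interface counting are standard in the study of long-range forces.\cite{LP,LMP,Presutti} The new elements are the bound (\ref{inside}), which compares the two phases in regions of arbitrary shape without an expansion around either of them, and the continuity argument in the size of the sample that removes its hypothesis.

The result has definite limits. We have not estimated $\gamma_0$, and the value that the proof would give is very small. No claim is made for $\lambda_1=1.8$ or for the other numerical cases of Ref.\ \onlinecite{MRL}. A set of attraction strengths of measure zero is excluded, which contains any triple point of the van der Waals theory. The proof establishes a jump in density but does not determine whether the denser phase is a liquid or a crystal, a question that is open for dense hard spheres themselves. It also says nothing about the singularity at the critical point.

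\end{document}
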